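\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,url,fullpage}
\usepackage[utf8]{inputenc}
\usepackage{theorem}

{\theorembodyfont{\slshape}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}}

{\theorembodyfont{\upshape}
\newtheorem{remark}[proposition]{Remark}}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\HH{{\mathbb H}}
\newcommand\OO{{\mathcal O}}
\newcommand\EE{{\mathcal E}}
\newcommand\FF{{\mathcal F}}
\newcommand\NN{{\mathcal N}}
\newcommand\PP{{\mathcal P}}
\newcommand\Gal{{\mathrm{Gal}}}
\newcommand\mean{\mathop{\mathrm{mean}}\limits_\rho}
\newcommand\eps\varepsilon
\newcommand\qed{\hfill$\square$}

\title{Heights of CM-Values of Algebraic Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

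\maketitle

\begin{abstract}
We prove that the values at CM-points of all algebraic functions in~$n$ variables, of bounded degree and defined over number fields of bounded degree, include only finitely many numbers of bounded height. This follows from an André--Oort theorem for the hypersurfaces ${F(x_1,\dots,x_n,t)=0}$ in which the discriminants are bounded in terms of the height of~$t$, whatever the degree of~$t$ may be.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

A \textsl{singular modulus} is a number ${x=j(\tau)}$, where~$\tau$ is a quadratic point of the upper half-plane~$\HH$. We write $\Delta(x)$ for the discriminant of its order of complex multiplication. A \textsl{CM-point} is a point ${P=(x_1,\dots,x_n)\in\C^n}$ whose coordinates are singular moduli, and we set ${\Delta(P)=\max_i|\Delta(x_i)|}$. Number fields are subfields of~$\C$, and~$h$ is the absolute logarithmic height.

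A \textsl{special subvariety} of~$\C^n$ is an irreducible component of a set defined by equations of two kinds:
\begin{itemize}
\item ${X_i=x}$, where~$x$ is a singular modulus;
\item ${\Phi_N(X_i,X_k)=0}$, where ${i\ne k}$ and~$\Phi_N$ is the modular polynomial of level~$N$.
\end{itemize}
The CM-points of a variety ${V\subset\C^n}$ lie on finitely many special subvarieties contained in~$V$. This was proved by André~\cite{An98} for ${n=2}$, by Edixhoven~\cite{Ed05} under the Generalized Riemann Hypothesis, and by Pila~\cite{Pi11} in general. For effective results see \cite{Ku12,BMZ13,Bi20,Fo26}. A completely explicit example is the following theorem of Allombert, Bilu and Pizarro-Madariaga~\cite{ABP15}.

\begin{theorem}
\label{thabp}
A CM-point on a non-special straight line in~$\C^2$ defined over~$\Q$ has degree at most~$2$.
\end{theorem}

These results are proved by moving a CM-point with the automorphisms that fix~$V$, so the bounds depend on the degree of a field of definition of~$V$. This is true even of Fowler's recent bound~\cite{Fo26} for asymmetric plane curves, which is linear in the height of~$V$. Hence they give no uniform information on the equation
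$$
f(x_1,\dots,x_n)=t,
$$
where~$f$ is a rational function and~$t$ runs over algebraic numbers of unbounded degree. Can such a~$t$ have small height?

For ${n=1}$ it cannot. Indeed, $h(x)$ grows at least like $\log|\Delta(x)|$, see \cite{Co98,Ha15,BHK20}, and $h(f(x))$ is comparable with $h(x)$ for non-constant~$f$. For ${n\ge2}$ there is no such comparison, because the numerator and the denominator of $f(P)$ might cancel almost completely. The earlier results known to us require~$t$ to be constrained by a group law: a root of unity~\cite{Pi11}, or a point of a finite rank subgroup of an elliptic curve~\cite{BuP09,PT22}.

In this article we answer the question for every~$n$, for all algebraic functions, and uniformly in their coefficients. Let~$K$ be a number field, let ${F\in K[X_1,\dots,X_n,T]}$, and put
\begin{equation}
\label{edata}
D=\max\{2,\,[K:\Q],\,\deg F\},\qquad m=\deg_TF.
\end{equation}
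We call~$t$ a \textsl{value of~$F$ at~$P$} if $F(P,T)$ is a non-zero polynomial having~$t$ as a root. Rational functions correspond to ${m=1}$.

\begin{theorem}
\label{thmain}
There is an effective constant~$C$, depending only on~$n$, with the following property. Let~$t$ be a value of~$F$ at a CM-point~$P$.
\begin{enumerate}
\item
Either
\begin{equation}
\label{emain}
\log\Delta(P)\le C\bigl(m\,h(t)+\log D\bigr),
\end{equation}
or~$P$ lies on a special subvariety of positive dimension on which $F(X_1,\dots,X_n,t)$ vanishes.
\item
In both cases~$t$ is a value of~$F$ at some CM-point satisfying~\eqref{emain}.
\end{enumerate}
\end{theorem}

Neither the degree of~$t$ nor the height of~$F$ occurs in~\eqref{emain}. The next statement has no exceptional cases.

\begin{corollary}
\label{cnorth}
Every value~$t$ of~$F$ at a CM-point satisfies
$$
\log[\Q(t):\Q]\le(nC+2)\bigl(m\,h(t)+\log D\bigr).
$$
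In particular, if~$n$ and~$D$ are bounded while~$K$,~$F$ and~$P$ vary, then only finitely many values of bounded height occur.
\end{corollary}

The main step is an inequality for points that avoid all special subvarieties of small complexity. Call a CM-point \textsl{$R$-generic} if ${|\Delta(x_i)|>R}$ for all~$i$, and ${\Phi_N(x_i,x_k)\ne0}$ for all ${i\ne k}$ and ${N\le R}$.

\begin{theorem}
\label{thgen}
For ${n\ge1}$ and ${0<\eps<1}$ there are effective ${c,\delta>0}$ with the following property. Let~$P$ be a $\Delta(P)^\eps$-generic CM-point, and let~$F$ be irreducible over~$K$, with ${D\le\Delta(P)^\delta}$. If ${F(P,t)=0}$, then
$$
\deg_TF\cdot h(t)\ \ge\ c\,\max_i\deg_{X_i}F\cdot\log\Delta(P).
$$
\end{theorem}

\begin{remark}
\begin{enumerate}
\item
Inequality~\eqref{emain} is best possible apart from the value of~$C$. For the first term, take ${F=T^m-X_1}$ and use Lemma~\ref{lheight}. For the second, take ${t=0}$ and ${F=T-H(X_1)}$, where~$H$ is a Hilbert class polynomial. The analogue of Corollary~\ref{cnorth} for roots of unity is plainly false.

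\item
For ${n=1}$ and fixed~$F$, Theorem~\ref{thgen} follows from Néron's quasi-equivalence of heights on a curve. For ${n\ge2}$ no such inequality holds at arbitrary algebraic points. Taking ${F=gT-f}$ with coprime~$f$ and~$g$, we see that at generic CM-points a fixed proportion of the expected height of $f(P)/g(P)$ survives cancellation. The proportion does not depend on~$f$ and~$g$.

\item
The proofs rely on the zero-free half-plane for Dirichlet $L$-functions from the recent preprint~\cite{OAI26}, quoted as Theorem~\ref{thqrh}. The case ${t=0}$ of Theorem~\ref{thmain} is an effective and uniform André--Oort statement, which contains Theorem~\ref{thabp} with an unspecified constant in place of~$2$. For that case Edixhoven's argument~\cite{Ed05} together with Theorem~\ref{thqrh} is enough. What is new here is the dependence on~$t$.

\item
Theorem~\ref{thgen} is proved by the determinant method of Bombieri and Pila~\cite{BP89}, in the $p$-adic form of Heath-Brown~\cite{HB02}, using many primes at once as Salberger~\cite{Sa23} does. At an inert prime~$p$ the conjugates of~$P$ fall into at most~$p^n$ residue classes. In dimension~$n$ this produces a gain proportional to the divergent sum ${\sum(\log p)/p}$. In one variable, compare the discriminant computations of Gross and Zagier~\cite{GZ85} and the height bound of Bombieri and Zannier~\cite{BZ01}.
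\end{enumerate}
\end{remark}

Sections~\ref{sprimes} and~\ref{smod} collect the arithmetic and geometric tools. In Section~\ref{sdet} we prove Theorem~\ref{thgen}. In Section~\ref{sproof} we reduce Theorem~\ref{thmain} to the generic case.

Unless stated otherwise, the constants implied by $O(\cdot)$ and~$\ll$ are effective and depend only on~$n$.

\section{Singular Moduli and Small Primes}
\label{sprimes}

In this section we state the analytic input and deduce the two standard consequences that we need.

\begin{theorem}[{\cite[Theorem~1.1]{OAI26}}]
\label{thqrh}
No Dirichlet $L$-function, including $\zeta(s)$, has a zero with ${\mathrm{Re}\,s>7/8}$.
\end{theorem}

Any fixed number smaller than~$1$ in place of $7/8$ would do, after changing the exponent~$20$ below.

\subsection{Split and Inert Primes}

Let ${P=(x_1,\dots,x_n)}$ be a CM-point. A prime~$p$ is \textsl{split} for~$P$ if ${(\Delta(x_i)/p)=1}$ for all~$i$, and \textsl{inert} for~$P$ if ${(\Delta(x_i)/p)=-1}$ for all~$i$. We use the following classical facts; see \cite[Chapters~10 and~13]{La87}.

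\begin{proposition}
\label{pcm}
The~$x_i$ are algebraic integers. They and their conjugates lie in a Galois extension of~$\Q$ (the compositum of the ring class fields) which is unramified at all split and all inert primes. Moreover:
\begin{enumerate}
\item
if~$\ell$ is split and~$\sigma$ is a Frobenius element at~$\ell$, then ${\Phi_\ell(x_i,\sigma x_i)=0}$ for all~$i$;
\item
if~$p$ is inert, then at any place above~$p$ every conjugate of every~$x_i$ reduces to a supersingular $j$-invariant. There are at most~$p$ supersingular $j$-invariants in characteristic~$p$.
\end{enumerate}
\end{proposition}

\begin{lemma}
\label{lprimes}
There is ${C_1=C_1(n)}$ such that for ${y\ge C_1(\log\Delta(P))^{20}}$ each of the sums
$$
\sum_{y<p\le2y,\ p\ \mathrm{split}}\log p,\qquad \sum_{y<p\le2y,\ p\ \mathrm{inert}}\log p
$$
is at least $2^{-n-1}y$.
\end{lemma}

\paragraph{Proof.}
Let~$\chi$ be a character modulo~$q$. Theorem~\ref{thqrh} and the explicit formula \cite[Chapters~19 and~20]{Da00} give
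$$
\sum_{y<p\le2y}\chi(p)\log p=\delta_\chi y+O\bigl(y^{7/8}\log^2(qy)\bigr),
$$
where~$\delta_\chi$ is~$1$ for principal~$\chi$ and~$0$ otherwise. For ${I\subset\{1,\dots,n\}}$ put ${\chi_I=\prod_{i\in I}(\Delta(x_i)/\cdot)}$. Away from the prime divisors of the discriminants, the indicator functions of the split and of the inert primes are ${2^{-n}\sum_I(\pm1)^{|I|}\chi_I}$.

Since ${\chi_I(-1)=(-1)^{|I|}}$, a principal~$\chi_I$ has~$|I|$ even, and so it occurs with a positive sign. Therefore both sums are at least ${2^{-n}y-O\bigl(y^{7/8}\log^2(y\Delta(P))\bigr)}$, and the lemma follows. \qed

\subsection{Heights and Degrees}

\begin{lemma}
\label{lheight}
There is an absolute constant~$C_0$ such that every singular modulus~$x$ of discriminant~$\Delta$ satisfies
$$
h(x)\le C_0\log|\Delta|,\qquad |\Delta|^{1/3}\ll[\Q(x):\Q]\le|\Delta|.
$$
\end{lemma}

\paragraph{Proof.}
Write ${\Delta=df^2}$ with~$d$ fundamental, and put ${\chi=(d/\cdot)}$. By the Chowla--Selberg formula, an elliptic curve with complex multiplication by the maximal order has stable Faltings height
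$$
\frac14\log|d|+\frac12\,\frac{L'(1,\chi)}{L(1,\chi)}+O(1);
$$
see \cite{Co98} or \cite[Section~4]{BHK20}. Up to an error $O(\log|d|)$, the logarithmic derivative is the sum of $(1-\rho)^{-1}$ over the $O(\log|d|)$ non-trivial zeros~$\rho$ with ${|\mathrm{Im}\,\rho|<1}$ \cite[Chapter~16]{Da00}. By Theorem~\ref{thqrh} each term has absolute value at most~$8$. So this Faltings height is $O(\log|d|)$.

A curve with invariant~$x$ is related to such a curve by an isogeny of degree~$f$, which changes the Faltings height by at most ${\frac12\log f}$ \cite[Lemma~5]{Fa83}. The comparison of the Faltings height with the height of the $j$-invariant \cite[Proposition~2.1]{Si86} now gives the first inequality.

One conjugate of~$x$ has absolute value at least ${e^{\pi|\Delta|^{1/2}}-2079}$ \cite[Lemma~1]{BMZ13}. Hence ${[\Q(x):\Q]\,h(x)\gg|\Delta|^{1/2}}$ for large~$|\Delta|$, which gives the lower bound for the degree. The upper bound follows by counting reduced quadratic forms. \qed

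\section{Modular Curves and Hecke Correspondences}
\label{smod}

In this section we recall two geometric results. From the second we deduce that a generic CM-point satisfies no equation of small degree.

\subsection{Gonality}

Let ${g_1,\dots,g_k}$ be integer $2\times2$ matrices of positive determinant, and put
$$
\EE_0=\C\bigl(j(z),j(g_1z),\dots,j(g_kz)\bigr),\qquad \mu=[\EE_0:\C(j)].
$$
This field lies between $\C(j)$ and the function field of some $X(N)$. Hence it is the function field of the modular curve of a congruence subgroup of index~$\mu$ in $\mathrm{PSL}_2(\mathbb Z)$. Abramovich \cite[Theorem~0.1]{Ab96} proved that this curve has gonality at least $7\mu/800$ over~$\C$. Gonality is unchanged by extension of an algebraically closed ground field, and does not decrease on passing to a cover \cite[Proposition~A.1]{Po07}. This gives the following.

\begin{proposition}
\label{pgon}
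Let ${\Omega\supset\C}$ be an algebraically closed field over which~$j$ is transcendental, and let ${\EE=\Omega\EE_0}$. If ${\vartheta\notin\Omega}$ is algebraic over~$\EE$, then ${[\EE(\vartheta):\Omega(\vartheta)]\ge7\mu/800}$.
\end{proposition}

\subsection{Equations of Small Degree}

The degree of a closed set ${Z\subset\C^n}$ is the sum of the degrees of its irreducible components. It satisfies Bézout's inequality and does not increase under linear projections~\cite{He83}. For a prime~$\ell$, let $T_\ell Z$ be the set of points~$y$ for which some ${z\in Z}$ satisfies ${\Phi_\ell(z_i,y_i)=0}$ for all~$i$. It is closed, and ${\deg T_\ell Z\le(2\ell)^n\deg Z}$. The next statement is contained in Theorem~4.1 of~\cite{Ed05}.

\begin{proposition}[Edixhoven]
\label{pedix}
Suppose that the irreducible components of~$Z$ have the same dimension and that each of them contains a CM-point. If ${Z\subset T_\ell Z}$ for a prime ${\ell>\max\{13,\deg Z\}}$, then all components of~$Z$ are special.
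\end{proposition}

The argument below is a quantitative form of Edixhoven's method.

\begin{proposition}
\label{pnoeq}
There is ${C_2=C_2(n)\ge1}$ with the following property. Let~$P$ be a CM-point and ${Q\ge\max\{2,\log\Delta(P)\}}$. If~$P$ is $Q^{C_2}$-generic, then no non-zero polynomial of degree at most~$Q$, over a number field of degree at most~$Q$, vanishes at~$P$.
\end{proposition}

\paragraph{Proof.}
Suppose that such a polynomial exists. Taking its norm, we find a $\Q$-irreducible closed set ${Z\ne\C^n}$ of degree at most~$Q^2$ that contains~$P$. Its components are conjugate, so they have the same dimension and each contains a CM-point.

Assume that they are not all special. By Lemma~\ref{lprimes} there is a split prime ${\ell\le Q^{O(1)}}$ exceeding ${\max\{13,\deg Z\}}$. Since~$Z$ contains all conjugates of~$P$, Proposition~\ref{pcm} gives ${P\in T_\ell Z}$. Proposition~\ref{pedix} gives ${Z\not\subset T_\ell Z}$. Replace~$Z$ by a $\Q$-irreducible component of ${Z\cap T_\ell Z}$ that contains~$P$. The dimension drops, and the new degree is at most ${(2\ell)^n(\deg Z)^2}$.

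After fewer than~$n$ steps we reach a $\Q$-irreducible ${Z\ne\C^n}$ of degree at most $Q^{O(1)}$, containing~$P$, whose components are special. Let~$S$ be a component through~$P$. If some~$X_i$ is constant on~$S$, then~$Z$ has at least ${[\Q(x_i):\Q]}$ components, so ${|\Delta(x_i)|\le Q^{O(1)}}$ by Lemma~\ref{lheight}. Otherwise~$S$ dominates a curve ${\Phi_N(X_i,X_k)=0}$, and ${N\le\deg\Phi_N\le\deg Z}$. In either case~$P$ is not $Q^{C_2}$-generic if~$C_2$ is large enough. \qed

\section{Generic CM-Points}
\label{sdet}

In this section we prove the following more precise form of Theorem~\ref{thgen}. It matters for Section~\ref{sproof} that~$A$ does not depend on~$\eps$.

\begin{proposition}
\label{pkey}
Put ${A=(n+12)C_2}$. For ${0<\eps\le1}$ there are effective ${c,\Delta_0>0}$, depending only on~$n$ and~$\eps$, with the following property. Let~$P$ be a CM-point, let ${\Delta\ge\max\{\Delta(P),\Delta_0\}}$ be a real number, and put ${Q=\Delta^\eps}$. Assume that~$P$ is $Q^A$-generic. Let ${G\in K[X_1,\dots,X_n,T]}$ be irreducible, with
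$$
[K:\Q]\le Q,\qquad \deg G\le Q,\qquad G(P,t)=0.
$$
Put ${a=\max_i\deg_{X_i}G}$ and ${b=\deg_TG}$. Then ${b\ge1}$ and ${b\,h(t)\ge c\,a\log\Delta}$.
\end{proposition}

To obtain Theorem~\ref{thgen}, apply this with ${\Delta=\Delta(P)}$ and with $\eps/A$ in place of~$\eps$. Choose ${\delta\le\eps/A}$ so small that ${\Delta^\delta\ge2}$ forces ${\Delta\ge\Delta_0}$.

\subsection{A Local Estimate}

\begin{lemma}
\label{llocal}
Let~$\OO$ be the ring of integers of a finite extension of~$\Q_p$, and consider an ${N\times N}$ matrix over~$\OO$. Suppose that~$N'$ of its rows are divided into at most~$s$ classes. Suppose that for each class there is a vector ${\psi\in\OO[[Y_1,\dots,Y_n]]^N}$ such that every row of the class equals $\psi(y)$ for some ${y\in(p\OO)^n}$. Then, for every integer ${k\ge1}$, the determinant~$\Theta$ satisfies
$$
|\Theta|_p\le p^{-k(N'-sk^n)}.
$$
\end{lemma}

\paragraph{Proof.}
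There are at most~$k^n$ monomials of degree less than~$k$. So each row of a class can be written as ${v+p^kw}$, where ${v,w\in\OO^N}$ and~$v$ lies in a space of dimension at most~$k^n$ that depends only on the class. Expand~$\Theta$ by linearity in these rows. In a non-zero term at most~$k^n$ rows of each class are of type~$v$. Hence at least ${N'-sk^n}$ rows are of type~$p^kw$. \qed

\subsection{Linear Independence}

We begin the proof of Proposition~\ref{pkey}. Throughout, $\Delta_0$ is taken large in terms of~$n$ and~$\eps$.

By Proposition~\ref{pnoeq}, no non-zero polynomial in ${K[X_1,\dots,X_n]}$ of degree at most~$Q^{n+12}$ vanishes at~$P$. Hence ${b\ge1}$ and ${G(P,T)\ne0}$. In particular~$t$ is algebraic and
\begin{equation}
\label{erel}
[K(P,t):\Q(P)]\le Q^2.
\end{equation}
We may assume that ${a=\deg_{X_1}G\ge1}$. If ${h(t)>Q^2}$, then ${h(t)\ge a\log\Delta}$ and we are done. By Lemma~\ref{lheight} we may therefore assume that
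\begin{equation}
\label{eheights}
h(t)\le Q^2,\qquad h(x_i)\le C_0\log\Delta\le Q.
\end{equation}

\begin{lemma}
\label{ldiv}
If ${H\in K[X_1,\dots,X_n,T]}$ has degree at most $Q^{n+10}$ and ${H(P,t)=0}$, then~$G$ divides~$H$.
\end{lemma}

\paragraph{Proof.}
Otherwise the resultant of~$G$ and~$H$ with respect to~$T$ is a non-zero polynomial of degree at most ${2Q^{n+11}\le Q^{n+12}}$ that vanishes at~$P$. \qed

\bigskip

Fix a finite Galois extension~$E$ of~$\Q$ containing $K(P,t)$. For each ${p\le\infty}$ fix an extension of ${|\cdot|_p}$ to~$E$. Below, means are taken over ${\rho\in\Gal(E/\Q)}$. For ${\alpha\in E^\times}$ we have
\begin{equation}
\label{eprod}
\sum_{p\le\infty}\mean\log|\rho\alpha|_p=0,\qquad \sum_{p\le\infty}\mean\log^+|\rho\alpha|_p=h(\alpha).
\end{equation}
Recall also that for ${\alpha_1,\dots,\alpha_N\in E}$ the rank of the matrix ${(\sigma\alpha_l)}$, with~$\sigma$ running over $\Gal(E/K)$, is the dimension of the $K$-span of the~$\alpha_l$.

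Scale~$G$ so that one coefficient is~$1$. Write $|G|_p$ for the largest absolute value of a coefficient, and put ${h(G)=\sum_p\mean\log|G^\rho|_p}$. Put also
$$
\xi=\frac{\partial G}{\partial T}(P,t).
$$
By Lemma~\ref{ldiv} we have ${\xi\ne0}$.

\begin{lemma}
\label{lhg}
We have ${h(G)\ll Q^{n+4}}$ and ${h(\xi)\ll Q^{n+4}}$.
\end{lemma}

\paragraph{Proof.}
Let ${\nu\ll Q^{n+1}}$ be the number of monomials occurring in~$G$, and let~$v$ be the vector of their values at $(P,t)$. By~\eqref{eheights} the affine height of~$v$ is $O(Q^3)$. By Lemma~\ref{ldiv}, the only $K$-linear relations between the entries of~$v$ are the scalar multiples of~$G$. So the $K$-conjugates of~$v$ form a matrix of rank ${\nu-1}$, and the coefficients of~$G$ are proportional to the signed maximal minors of ${\nu-1}$ of its rows. Hence ${h(G)\ll\nu(Q^3+\log\nu)\ll Q^{n+4}}$. Finally, ${h(\xi)\le h(G)+O(Q^3)}$. \qed

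\subsection{Good Primes}

Let~$p$ be inert for~$P$. Call~$\rho$ \textsl{good at~$p$} if
$$
|G^\rho|_p=1,\qquad |\rho t|_p\le1,\qquad |\rho\xi|_p=1.
$$
Let~$\PP$ be the set of inert primes~$p$, with ${Q^{n+7}<p\le Q^{n+8}}$, at which at least half of all~$\rho$ are good.

\begin{lemma}
\label{lgood}
We have ${\sum_{p\in\PP}(\log p)/p\ge2^{-n-3}\log Q}$.
\end{lemma}

\paragraph{Proof.}
The quantity
$$
w_p(\rho)=\log|G^\rho|_p+\log^+|\rho t|_p+\bigl|\log|\rho\xi|_p\bigr|
$$
is a sum of non-negative terms, and it vanishes exactly when~$\rho$ is good. An inert prime is unramified in $\Q(P)$, so by~\eqref{erel} its ramification indices in $K(P,t)$ are at most~$Q^2$. Hence ${w_p(\rho)\ge Q^{-2}\log p}$ when~$\rho$ is not good. On the other hand,
$$
\sum_p\mean w_p(\rho)\le h(G)+h(t)+2h(\xi)\ll Q^{n+4}.
$$
So the inert primes at which fewer than half of all~$\rho$ are good satisfy ${\sum\log p\ll Q^{n+6}}$. Those of them that exceed $Q^{n+7}$ contribute $O(1/Q)$ to ${\sum(\log p)/p}$.

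The range ${(Q^{n+7},Q^{n+8}]}$ contains at least $\log Q$ disjoint intervals $(y,2y]$. By Lemma~\ref{lprimes}, the inert primes in each of them contribute at least $2^{-n-2}$ to this sum. The lemma follows. \qed

\subsection{The Determinant}

Define
$$
\kappa=\frac{2^{n+6}(nC_0+2)}{\eps},\qquad L=\lceil Q^{n+8}\rceil,\qquad B=\left\lceil\frac{4\kappa^nLb}{a}\right\rceil,\qquad N=aL^{n-1}B.
$$
Since ${a\le L}$ and~$\Delta$ is large, we have
\begin{equation}
\label{eparam}
N\ge4b(\kappa L)^n,\qquad B\le\frac{8\kappa^nLb}{a},\qquad nL+B\le Q^{n+10},\qquad \log N\le L.
\end{equation}
Let ${M_1,\dots,M_N}$ be the monomials
$$
X_1^{\alpha_1}\cdots X_n^{\alpha_n}T^\beta\qquad(\alpha_1<a,\quad \alpha_2,\dots,\alpha_n<L,\quad \beta<B).
$$
A non-zero linear combination of them has degree less than~$a$ in~$X_1$, so it is not divisible by~$G$. By Lemma~\ref{ldiv} the numbers $M_l(P,t)$ are linearly independent over~$K$. Hence there are ${\sigma_1,\dots,\sigma_N\in\Gal(E/K)}$ such that
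$$
\Theta=\det\bigl(M_l(\sigma_iP,\sigma_it)\bigr)_{1\le i,l\le N}\ne0.
$$
For every~$\rho$ we have the trivial estimates
\begin{align}
\label{einf}
\log|\rho\Theta|_\infty&\le N\log N+\sum_{i=1}^N\Bigl(L\sum_{l=1}^n\log^+|\rho\sigma_ix_l|_\infty+B\log^+|\rho\sigma_it|_\infty\Bigr),\\
\label{efin}
\log|\rho\Theta|_p&\le B\sum_{i=1}^N\log^+|\rho\sigma_it|_p\qquad(p<\infty).
\end{align}
At the primes of~$\PP$ the second estimate can be improved.

\begin{lemma}
\label{lgain}
For ${p\in\PP}$ we have
$$
\mean\log|\rho\Theta|_p\le NB\,\mean\log^+|\rho t|_p-\frac{N\kappa L}{8}\cdot\frac{\log p}{p}.
$$
\end{lemma}

\paragraph{Proof.}
Let~$\OO$ be the ring of integers of the completion of~$E$ at ${|\cdot|_p}$, and fix~$\rho$. The $i$th row of $\rho\Theta$ consists of the values of our monomials at ${(P_i,t_i)=(\rho\sigma_iP,\rho\sigma_it)}$. All these points are zeros of the same polynomial~$G^\rho$. Call the row \textsl{good} if $\rho\sigma_i$ is good at~$p$, and let $N'(\rho)$ be the number of good rows.

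Put two good rows in the same class if their points have the same reduction modulo the maximal ideal of~$\OO$. By Proposition~\ref{pcm} there are at most~$p^n$ possible reductions of~$P_i$. Once this reduction is given, the reduction of~$t_i$ is a simple root of the reduction of $G^\rho(P_i,T)$. So there are at most~$bp^n$ classes.

Fix a point $(P_i,t_i)$ of a class. The coefficients of~$G^\rho$ lie in~$\OO$, and its $T$-derivative at this point is a unit. By Hensel's lemma there is ${\varphi\in\OO[[Y_1,\dots,Y_n]]}$ with
$$
\varphi(0)=t_i,\qquad G^\rho\bigl(P_i+Y,\varphi(Y)\bigr)=0.
$$
Let $(P_{i'},t_{i'})$ be any point of the same class, and put ${y=P_{i'}-P_i}$. The coordinates of~$y$ lie in the maximal ideal, and they belong to a field unramified at~$p$. Therefore ${y\in(p\OO)^n}$. By the uniqueness in Hensel's lemma, ${t_{i'}=\varphi(y)}$. Thus every row of the class is a value of ${\psi=\bigl(M_l(P_i+Y,\varphi(Y))\bigr)_l}$ at a point of $(p\OO)^n$.

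Divide each row having ${|t_i|_p>1}$ by~$t_i^B$. This makes the matrix integral and leaves the good rows unchanged. Lemma~\ref{llocal} with ${k=\lfloor\kappa L/p\rfloor}$ gives
$$
\log|\rho\Theta|_p\le B\sum_{i=1}^N\log^+|\rho\sigma_it|_p-k\bigl(N'(\rho)-bp^nk^n\bigr)\log p.
$$
Now take the mean over~$\rho$. The mean of $N'(\rho)$ is at least $N/2$, because ${p\in\PP}$. We have ${bp^nk^n\le N/4}$ by~\eqref{eparam}, and ${k\ge\kappa L/(2p)}$ because ${p\le\kappa L}$. This proves the lemma. \qed

\bigskip

Apply the product formula~\eqref{eprod} to~$\Theta$. Use Lemma~\ref{lgain} at the primes of~$\PP$, and~\eqref{einf},~\eqref{efin} at the other places. After division by~$N$ we obtain
$$
\frac{\kappa L}{8}\sum_{p\in\PP}\frac{\log p}{p}\le L\sum_{l=1}^nh(x_l)+B\,h(t)+\log N.
$$
By Lemma~\ref{lgood} and the choice of~$\kappa$, the left-hand side is at least ${(nC_0+2)L\log\Delta}$. By~\eqref{eheights} and~\eqref{eparam}, the right-hand side is at most
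$$
(nC_0+1)L\log\Delta+\frac{8\kappa^nLb}{a}\,h(t).
$$
Hence ${b\,h(t)\ge(8\kappa^n)^{-1}a\log\Delta}$. This proves Proposition~\ref{pkey}. \qed

\section{Proof of Theorem~\ref{thmain}}
\label{sproof}

Let~$t$ be a value of~$F$ at~$P$, and put ${\Delta=\Delta(P)}$. We assume that
\begin{equation}
\label{econtra}
\log\Delta>C\bigl(m\,h(t)+\log D\bigr),
\end{equation}
where~$C$ is large in terms of~$n$. In particular ${\Delta>2^C}$ is large. We will construct a special subvariety ${S\ni P}$ of positive dimension on which $F(X_1,\dots,X_n,t)$ vanishes. We will then find on~$S$ a CM-point with smaller discriminants at which~$t$ is still a value of~$F$.

Let~$A$ be the largest of the constants~$A$ of Proposition~\ref{pkey} in dimensions ${1,\dots,n}$, and put ${\lambda=(2n+3)A}$.

\subsection{Separating the Scales}

For ${i\ne k}$ let $N_{ik}$ be the least~$N$ with ${\Phi_N(x_i,x_k)=0}$, or~$\infty$ if there is none. This is the least degree of an isogeny between the two curves, so ${N_{il}\le N_{ik}N_{kl}}$ for distinct ${i,k,l}$.

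There are at most~$n^2$ numbers $|\Delta(x_i)|$ and~$N_{ik}$. Hence one of the ${n^2+1}$ disjoint intervals
$$
(Q,Q^\lambda],\qquad Q=\Delta^{\lambda^{-k}}\qquad(k=2,\dots,n^2+2)
$$
contains none of them. Fix this~$Q$. Then ${Q^\lambda<\Delta}$, and ${D\le Q}$ by~\eqref{econtra}.

Call an index~$i$ \textsl{small} if ${|\Delta(x_i)|\le Q}$, and \textsl{large} otherwise. At least one index is large. Declare two distinct large indices equivalent if ${N_{ik}\le Q}$. This relation is transitive, because no~$N_{il}$ lies in $(Q,Q^2]$. Choose a representative in each of the ${r\ge1}$ classes, and let ${u_s=j(\tau_s)}$, for ${s=1,\dots,r}$, be the corresponding coordinates of~$P$. By the choice of~$Q$,
\begin{equation}
\label{eugen}
\text{the CM-point $u=(u_1,\dots,u_r)$ is $Q^\lambda$-generic.}
\end{equation}

If~$i$ lies in the $s$th class, write ${x_i=j(g_i\tau_s)}$, where~$g_i$ is a primitive integer matrix of positive determinant ${N_i\le Q}$. For the representative we take ${g_i=1}$. Define holomorphic functions on~$\HH^r$ by
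$$
\pi_i(z)=\begin{cases}x_i&\text{if $i$ is small},\\ j(g_iz_s)&\text{if $i$ lies in the $s$th class}.\end{cases}
$$
The image~$S$ of ${\pi=(\pi_1,\dots,\pi_n)}$ is a special subvariety of dimension~$r$, and it contains ${P=\pi(\tau_1,\dots,\tau_r)}$.

\subsection{An Irreducible Equation}

The functions ${U_s=j(z_s)}$ occur among the~$\pi_i$ and are algebraically independent. Write ${U=(U_1,\dots,U_r)}$. Inside the field of meromorphic functions on~$\HH^r$ put
$$
\FF=K(\pi_1,\dots,\pi_n),\qquad K'=\FF\cap\overline\Q .
$$
Each~$\pi_i$ has degree at most~$Q^2$ over $\Q(U)$. For small~$i$ this follows from Lemma~\ref{lheight}, and for large~$i$ from the equation ${\Phi_{N_i}(U_s,\pi_i)=0}$. Therefore
$$
[K':\Q]\le[\FF:\Q(U)]\le Q^{2n+1}.
$$

Consider the polynomials
$$
f(T)=F(\pi_1,\dots,\pi_n,T)\in\FF[T],\qquad \NN=\mathrm{Norm}_{\FF/K'(U)}f.
$$
They are non-zero because ${F(P,T)\ne0}$. The~$\pi_i$ are integral over $K'[U]$, so ${\NN\in K'[U,T]}$.

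A conjugate of~$f$ is obtained by replacing each non-constant~$\pi_i$ with a root of $\Phi_{N_i}(U_s,Y)$. These roots are holomorphic functions of the form $j(gz_s)$. It follows that
\begin{equation}
\label{efactor}
\NN(U,T)=f(T)f^*(T),
\end{equation}
where~$f^*$ has holomorphic coefficients. In particular, ${\NN(u,t)=0}$.

The $q$-expansions show that these roots are bounded by a constant (depending on~$N_i$) times ${(1+|U_s|)^{N_i}}$. So each conjugate of~$f$ grows at most like a polynomial of degree ${DQ\le Q^2}$ in $(U,T)$. Hence
$$
\deg\NN\le Q_1,\qquad\text{where}\quad Q_1=Q^{2n+3}.
$$

Let ${G\in K'[U,T]}$ be an irreducible factor of~$\NN$ with ${G(u,t)=0}$. Put ${a=\max_s\deg_{U_s}G}$ and ${b=\deg_TG}$. We have ${Q_1^A=Q^\lambda}$ and ${Q_1=\Delta^\eps}$, where ${\eps\le1}$ belongs to a finite set depending only on~$n$. By~\eqref{eugen}, Proposition~\ref{pkey} applies to~$u$,~$K'$ and~$G$, with~$Q_1$ in place of~$Q$. It gives ${b\ge1}$ and
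\begin{equation}
\label{eab}
h(t)\gg\frac ab\log\Delta.
\end{equation}

Take a root of~$G$, viewed as a polynomial in~$T$ over $K'(U)$. It is a root of some conjugate of~$f$. After applying an automorphism over $K'(U)$, we obtain a common root~$\vartheta$ of~$G$ and~$f$.

\subsection{The Equation Does Not Involve $U$}

The degree~$b$ may be as large as a power of~$\Delta$, so~\eqref{eab} alone says little. The bound for the gonality makes up for this loss.

\begin{lemma}
\label{lratio}
If ${a\ge1}$, then ${a/b\ge7/(800m)}$.
\end{lemma}

\paragraph{Proof.}
We may assume that ${a=\deg_{U_1}G}$. Let~$\Omega$ be the algebraic closure of ${\C(U_2,\dots,U_r)}$. By Gauss's lemma, $G$ is irreducible as a polynomial in $U_1,T$ over ${K'(U_2,\dots,U_r)}$. Its irreducible factors over~$\Omega$ are therefore conjugate. So they all have the same degrees~$a'$ in~$U_1$ and~$b'$ in~$T$, and ${a'/b'=a/b}$. One of the factors vanishes at $(U_1,\vartheta)$. Since ${a'\ge1}$, we have ${\vartheta\notin\Omega}$, and
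$$
[\Omega(U_1,\vartheta):\Omega(\vartheta)]=a',\qquad [\Omega(U_1,\vartheta):\Omega(U_1)]=b'.
$$

Let~$\EE_0$ be the field generated over~$\C$ by the~$\pi_i$ of the first class, and put ${\mu=[\EE_0:\C(U_1)]}$ and ${\EE=\Omega\EE_0}$. All other~$\pi_i$ lie in~$\Omega$. Hence ${f\in\EE[T]}$ and ${[\EE(\vartheta):\EE]\le m}$. By Proposition~\ref{pgon},
$$
\frac ab=\frac{[\EE(\vartheta):\Omega(\vartheta)]}{[\EE(\vartheta):\Omega(U_1)]}\ge\frac{7\mu/800}{m\mu}=\frac{7}{800m}.
$$
\qed

\bigskip

If ${a\ge1}$, then~\eqref{eab} and Lemma~\ref{lratio} give ${\log\Delta\ll m\,h(t)}$. This contradicts~\eqref{econtra} for large~$C$. Thus ${a=0}$.

\subsection{Completing the Proof}

We now know that~$G$ is an irreducible polynomial in $K'[T]$ with ${G(t)=0}$. Since~$K'$ is algebraically closed in~$\FF$, it stays irreducible over~$\FF$. It has a common root with~$f$, so it divides~$f$, and ${f(t)=0}$. In other words, $F(X_1,\dots,X_n,t)$ vanishes on~$S$. This proves the first assertion of Theorem~\ref{thmain}.

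For the second assertion, choose~$P$ with $\Delta(P)$ minimal among the CM-points at which~$t$ is a value of~$F$. Suppose that~\eqref{econtra} holds, and carry out the construction above.

The singular moduli $j(k\sqrt{-1})$, for integers ${1\le k\le Q_1+1}$, are distinct and have discriminants $-4k^2$. There are more than $\deg\NN$ of them. So there is a point ${z'=(k_1\sqrt{-1},\dots,k_r\sqrt{-1})}$, with all~$k_s$ in this range, such that
$$
\NN\bigl(j(z_1'),\dots,j(z_r'),T\bigr)\ne0.
$$
Put ${P'=\pi(z')}$. This is a CM-point. By~\eqref{efactor} we have ${F(P',T)\ne0}$, and ${F(P',t)=0}$ because ${P'\in S}$. So~$t$ is a value of~$F$ at~$P'$.

An isogeny of degree~$N$ multiplies the absolute value of the discriminant by at most~$N^2$. Hence
$$
\Delta(P')\le4(Q_1+1)^2Q^2\le Q_1^4\le Q^\lambda<\Delta(P).
$$
This contradicts the choice of~$P$, and Theorem~\ref{thmain} is proved. \qed

\paragraph{Proof of Corollary~\ref{cnorth}.}
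We may assume that~$P$ satisfies~\eqref{emain}. Lemma~\ref{lheight} gives ${[\Q(t):\Q]\le D^2\Delta(P)^n}$, and the inequality follows. Since ${m\le D}$, values of bounded height have bounded degree, and Northcott's theorem applies. \qed

\bigskip

Here is a geometric form of the result.

\begin{corollary}
\label{cgeom}
Let ${W\subset\C^n\times\C^k}$ be an irreducible closed subvariety defined over~$\overline\Q$, generically finite over its image in~$\C^n$. Suppose that~$W$ contains a Zariski dense set of algebraic points $(P,y)$ with~$P$ a CM-point and $h(y)$ bounded. Then~$W$ is the product of a special subvariety and a point.
\end{corollary}

\paragraph{Proof.}
On~$W$ each coordinate~$y_l$ satisfies an equation ${F_l(X_1,\dots,X_n,y_l)=0}$ over a number field, whose leading coefficient does not vanish identically on~$W$. Discard the points at which one of these leading coefficients vanishes. The remaining points are still dense, and by Corollary~\ref{cnorth} only finitely many~$y$ occur among them. So~$y$ is constant on~$W$. The first factor has a dense set of CM-points, hence is special by~\cite{Pi11}. \qed

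\begin{remark}
We end with two questions that this article does not settle.
\begin{enumerate}
\item
One would like to drop the finiteness hypothesis in Corollary~\ref{cgeom}, and conclude that~$W$ is the product of a special subvariety and a subvariety of~$\C^k$. This amounts to allowing several independent parameters in Theorem~\ref{thmain}. Our method fails there. A parameter not determined by~$P$ can take~$p^2$ values modulo an inert prime, and the sum that replaces ${\sum(\log p)/p}$ converges.

\item
It is natural to expect that, for fixed coprime~$f$ and~$g$, the cancellation in $f(P)/g(P)$ lowers the height by only $o(\log\Delta(P))$ at generic CM-points. Theorem~\ref{thgen} gives the right order of magnitude for this height, but not the asymptotic formula.
\end{enumerate}
\end{remark}

\end{document}
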